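\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\X{\mathcal X}
\def\A{\mathcal A}
\def\NN{\mathcal N}
\def\la{\langle}
\def\ra{\rangle}
\def\eps{\varepsilon}
\def\vt{\vartheta}

\begin{document}
\title[Gibbs dynamics for the weakly dispersive NLS]{Gibbs dynamics for the weakly dispersive NLS down to the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing Wick-ordered cubic NLS on the circle with dispersion $|D_x|^\alpha$, $\alpha<1$. For every $\alpha>\frac23$ we prove that the Galerkin dynamics with Gibbs initial data converge, globally in time and without extraction of a subsequence, to a measure-preserving flow. This is the whole range of $\alpha<1$ which is subcritical for the probabilistic scaling. It includes the interval $\frac23<\alpha\le\frac34$, where the Wick-ordered potential energy diverges. The proof does not use a resolution ansatz. We propagate from one scale to the next the analyticity of the flow under rotations of the Gaussian space, and deduce from it a polynomial bound on the linearized flow.
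\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
This article concerns the equation
\begin{equation}\label{FNLS}
i\partial_tu+|D_x|^\alpha u+|u|^2u=0,\qquad (t,x)\in\R\times\T,
\end{equation}
with data sampled from its Gibbs measure. Such data have regularity $H^{\frac{\alpha-1}2-}$, so lowering $\alpha$ both weakens the dispersion and roughens the data. The problem, raised by Sun and Tzvetkov \cite{ST1,ST2}, is to find how much dispersion is needed for the Gibbs measure to carry a flow.

The flow was constructed by Bourgain \cite{B1} for $\alpha=2$ and by Demirbas \cite{Dem} for $\alpha>\frac43$. Sun and Tzvetkov reached $\alpha>\frac65$ in \cite{ST1}. In \cite{ST2} they reached $\alpha>\frac{31-\sqrt{233}}{14}\approx1.124$, using ideas of Bringmann \cite{Br} and the random averaging operators of Deng, Nahmod and Yue \cite{DNY1}. Liang and Wang \cite{LW} then covered all $\alpha>1$, and showed that the smoothing on which these proofs rest is lost at $\alpha=1$. See \cite{WYZZ} for the fractional equation in two dimensions.

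For $\alpha\le1$ the data are no longer functions and the equation must be renormalized. In \cite{ST1}, weak solutions are obtained by compactness when $\frac78<\alpha\le1$. That argument does not show that the solution is determined by its initial value. To our knowledge, no published result constructs the flow for any $\alpha<1$.

The value $\alpha=1$ is exceptional because the group velocity is constant on each half-line. For $\alpha<1$ there is dispersion again. The interaction of three random waves of frequency $M$ then has relative size $M^{1-\frac{3\alpha}2}$ over a unit time. Hence the critical exponent for the probabilistic scaling of \cite{DNY1,DNY2} is $\alpha=\frac23$. It plays the role that dimension three plays for the usual cubic NLS. We construct the flow for all $\alpha\in(\frac23,1)$.

\subsection{Setup and the main result}
We give $\T$ total measure one. Let $\omega$ be the multiplier $\omega_k=1+|k|^\alpha$. Replacing $|D_x|^\alpha$ by $\omega$ only multiplies solutions by $e^{it}$. For dyadic $N$, let $\Pi_N$ be the projector on $E_N=\mathrm{span}\{e^{ikx}:|k|\le N\}$, and let $\sigma_N=\sum_{|k|\le N}\omega_k^{-1}$. Put
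\[
\NN_N(u)=(|\Pi_Nu|^2-2\sigma_N)\Pi_Nu,\qquad
h_N(u)=\frac12\int_\T\big(|\Pi_Nu|^4-4\sigma_N|\Pi_Nu|^2+2\sigma_N^2\big).
\]
Following \cite{B2,ST1}, we consider on $E_N$ the equation
\begin{equation}\label{Gal}
i\partial_tu+\omega u+\Pi_N\NN_N(u)=0 .
\end{equation}
Its Hamiltonian is $H_N(u)=\|\omega^{1/2}u\|_{L^2}^2+h_N(u)$. Its flow $\Phi_N(t)$ is global and preserves the probability measure $d\rho_N=Z_N^{-1}e^{-H_N}du$. We denote by $\mu$ the law of $\sum_kg_k\omega_k^{-1/2}e^{ikx}$, where the $g_k$ are independent standard complex Gaussians.

\begin{theorem}\label{main}
Let $\frac23<\alpha<1$ and $\sigma>\frac{1-\alpha}2$. There are a probability measure $\rho$ on $H^{-\sigma}(\T)$ and a measurable map $\phi\mapsto\Phi(\cdot)\phi$ from $H^{-\sigma}$ to $C(\R;H^{-\sigma})$ with the following properties.
\begin{itemize}
\item[(i)] The measures $\rho_N$ converge weakly to $\rho$. The functions $\NN_N$ converge to a limit $\NN$ in $L^p(\rho;H^{-1})$ for every $p<\infty$.
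\item[(ii)] Let $\phi_N$ be any random variables of law $\rho_N$ which converge in probability to $\phi$ in $H^{-\sigma}$. Then for every $T>0$,
\[
\sup_{|t|\le T}\|\Phi_N(t)\phi_N-\Phi(t)\phi\|_{H^{-\sigma}}\longrightarrow0\quad\text{in probability.}
\]
\item[(iii)] For $\rho$-almost every $\phi$, the function $u(t)=\Phi(t)\phi$ solves $i\partial_tu+\omega u+\NN(u)=0$, $u(0)=\phi$, in the Duhamel sense. For all $t,s\in\R$, the map $\Phi(t)$ preserves $\rho$ and $\Phi(t+s)=\Phi(t)\Phi(s)$ $\rho$-almost everywhere.
\item[(iv)] If $\alpha>\frac34$, then $\rho$ is equivalent to $\mu$, and the conclusion of {\rm(ii)} holds for $\phi$ of law $\mu$ and $\phi_N=\Pi_N\phi$.
\end{itemize}
\end{theorem}

Sequences as in (ii) exist by Skorokhod's theorem. By (iii), the Poincar\'e recurrence theorem applies. For $\alpha\le\frac34$ the variance of $h_N$ under $\mu$ diverges, as in the $\Phi^4_3$ model (see \cite{BDNY} for the wave dynamics of that model). This is why (ii) is stated for data of law $\rho_N$. For $\alpha\le\frac23$ even the Fourier coefficients of $\NN_N$ have divergent variance.

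The convergence in Theorem~\ref{main} is in probability, and the nonlinearity in \eqref{Gal} is truncated. We prove nothing for $\alpha\le\frac23$ or $\alpha=1$.

\subsection{Difficulties and the strategy}
The constructions in \cite{B2,DNY1,DNY2,ST2,LW} need the linearized nonlinearity to be small on an $X^{s,b}$ space. Here the linearization contains the operators
\[
w\longmapsto e^{i\xi x}u_M\int_\T w\,\overline{e^{i\xi x}u_M},
\]
where $u_M$ is the part of $u$ at frequency $M$. Their norm is about $M^{1-\alpha}$, and they do not oscillate in time when $|\xi|\lesssim M^{1-\alpha}$. Wick ordering does not remove them. Our argument needs no smallness of this operator. It has three parts.

\smallskip\noindent{\bf Gaussian coordinates.} A polynomial change of variables, triangular in frequency, turns $\rho_N$ into a Gaussian measure up to a very regular density. It is a perturbative version of the Knothe--Rosenblatt map, close to the trivializing maps of L\"uscher \cite{Lu}. The a priori bounds on $\rho_N$ come from the variational method of Barashkov and Gubinelli \cite{BG}.

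\smallskip\noindent{\bf The Liouville operator.} We let the vector field act on observables in Gaussian Sobolev spaces. The large terms above then cancel, and the contribution of frequency $M$, integrated over a time interval $I$, has norm $M^{-\delta}|I|^\gamma$ with $\gamma>\frac12$. The cancellation comes from the classical KMS identity (see \cite{AS}). Estimates of generators on Wiener space appear in \cite{AF,GP}, and the use of H\"older regularity in time follows \cite{Ly,G}.

\smallskip\noindent{\bf Analyticity under rotations.} The last estimate loses derivatives in the Gaussian variables, so we must know that the flow is smooth in these variables. We assume that the dynamics with interactions up to frequency $L$ remains polynomially stable under the rotations $g\mapsto g\cos\vt+z\sin\vt$. Here $z$ is an independent Gaussian and $\vt$ is complex with $|\vt|\le L^{-\eta}$. We then switch on the interactions up to frequency $L^4$. Invariance of the measure and the Liouville estimate bound finitely many Taylor coefficients of the new flow. A quantitative implicit function theorem turns these bounds into stability for $|\vt|\le L^{-3\eta}$. Since $L^{-3\eta}\ge(L^4)^{-\eta}$, the induction closes. This is the main new argument of the article.

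\smallskip\noindent{\bf Organization of the article.} Section 2 collects preliminary lemmas. In Section 3 we state four propositions and deduce Theorem~\ref{main} from them. Section 4 proves the induction step, Section 5 constructs the Gaussian coordinates, and Section 6 estimates the Liouville operator. The Appendix contains the a priori bounds.

\section{Notations and preliminaries}

\subsection{General notations}
From now on $\frac23<\alpha<1$. The letters $L,M,N,Q,R$ denote dyadic integers. We set $P_1=\Pi_1$ and $P_M=\Pi_M-\Pi_{M/2}$, and we call the frequencies selected by $P_M$ the \emph{block} $M$. We regard $E_N$ as a real Euclidean space with $\la u,v\ra=\mathrm{Re}\int u\bar v$. The words ``complex'' and ``holomorphic'' refer to its complexification, in which $u$ and $\bar u$ are independent variables.

All constants are independent of $N$. We write $O(L^{-\infty})$ for a quantity which is $O(L^{-q})$ for every $q$.

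\subsection{A counting lemma}
\begin{lemma}\label{count}
Let $M_1\ge M_2$, $\Lambda\ge1$ and $0\le D\lesssim M_1$. Fix $\xi$, a sign $\pm$, and an interval $J$ of length $\Lambda$. The number of $k_1,k_2$ in the blocks $M_1,M_2$ with
\[
k_1\pm k_2=\xi,\qquad |k_1-k_2|\ge D,\qquad \omega_{k_1}\pm\omega_{k_2}\in J
\]
is $O(\Lambda M_2^{1-\alpha}M_1/\la D\ra)$.
\end{lemma}
\begin{proof}
Discard $k_1=0$ and $k_2=0$. The first two conditions confine $k_2$ to $O(1)$ intervals. On them the derivative of the phase has modulus $|\omega'(k_1)-\omega'(k_2)|\gtrsim M_2^{\alpha-1}|k_1-k_2|/M_1$. This proves the bound for $D\ge1$. For $D<1$ it is trivial.
\end{proof}

\subsection{Probability tool-box}
Let $\nu$ be the standard Gaussian measure on $E_N$, and let $\nabla^*$ be the adjoint of $\nabla$ in $L^2(\nu)$. The letters $z,z_1,z_2,\dots$ denote independent variables of law $\nu$, and
\[
g^\vt=g\cos\vt+z\sin\vt .
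\]
For $F$ with values in a Hilbert space and $2\le p<\infty$, put $\|F\|_{m,p}=\sum_{i\le m}\|\nabla^iF\|_{L^p(\nu)}$, with Hilbert--Schmidt norms on tensors. We use three standard facts, whose constants do not depend on the dimension.
\begin{itemize}
\item Meyer's inequality \cite[\S1.5]{N}: $\|\nabla^*F\|_{m,p}\lesssim\|F\|_{m+1,p}$.
\item Smoothing by Mehler's formula: $\|\E_zF(g^\vt)\|_{m,p}\lesssim\vt^{-m}\|F\|_{L^p(\nu)}$ for $0<\vt\le1$.
\item Borell's inequality \cite[\S3.2]{LT}: a Banach-valued polynomial $D$ of degree at most $m$ in Gaussian variables satisfies $\mathbb P(\|D\|>\lambda\|D\|_{L^2})\lesssim\exp(-c\lambda^{2/m})$.
\end{itemize}
The next lemma is the Young case of the extension theorem of Lyons \cite{Ly}.

\begin{lemma}\label{young}
Let $\gamma>\frac12$. Suppose that for every $m$ the operators $\A_1(t),\dots,\A_n(t)$ are bounded from $\|\cdot\|_{m+4,p}$ to $\|\cdot\|_{m,p}$, uniformly in $t$, and that $\int_I\A_i(t)dt$ has norm $\lesssim\lambda_i|I|^\gamma$. Then
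\[
\Big\|\int_{s<t_1<\dots<t_n<t}\A_1(t_1)\cdots\A_n(t_n)F\Big\|_{m,p}\lesssim\lambda_1\cdots\lambda_n|t-s|^{\gamma n}\|F\|_{m+4n,p}.
\]
The constant does not depend on the pointwise bounds.
\end{lemma}
\begin{proof}
We use induction on $n\ge2$. The iterated integral over $I$ is the sum of those over its two halves and of products of shorter iterated integrals. These products are $O(\lambda_1\cdots\lambda_n|I|^{\gamma n})$. Bisect repeatedly. The products sum because $\gamma n>1$. The $2^j$ integrals left after $j$ bisections contribute $O(2^{j-jn})\to0$.
\end{proof}

\subsection{An implicit function lemma}
\begin{lemma}\label{IFT}
Let $\mathcal E$ be a complex Banach space and $\Lambda\ge1$. Let $\mathcal F(\zeta,x)\in\mathcal E$ be holomorphic and bounded by $\Lambda$ for $\zeta$ in the unit polydisc of $\mathbb C^n$ and $\|x-x_0\|<1$. Suppose that $\mathcal F(0,x_0)=0$ and that $D_x\mathcal F(0,x_0)$ is invertible. Let $x(\zeta)$ be the germ of the solution of $\mathcal F=0$, and let $\mathcal R(\zeta)=D_x\mathcal F(\zeta,x(\zeta))^{-1}$.

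Assume that the Taylor coefficients of $x$ of orders $1,\dots,m$ have norm at most $1$, and those of $\mathcal R$ of orders $0,\dots,m$ have norm at most $\Lambda$. There is $c=c(n,m)>0$ such that, if $|\zeta|\le\varrho$ and $\varrho^m\le c\Lambda^{-4}$, then $\mathcal F(\zeta,x)=0$ has a solution with
\[
\|x-x_0\|\lesssim\varrho,\qquad\|D_x\mathcal F(\zeta,x)^{-1}\|\lesssim\Lambda .
\]
\end{lemma}
\begin{proof}
Let $\tilde x,\tilde{\mathcal R}$ be the Taylor polynomials of order $m$. On a polydisc of fixed radius we have $\|\tilde x-x_0\|\le\frac12$. There $\mathcal F(\zeta,\tilde x)$ is $O(\Lambda)$, while $1-\tilde{\mathcal R}D_x\mathcal F(\zeta,\tilde x)$ and $1-D_x\mathcal F(\zeta,\tilde x)\tilde{\mathcal R}$ are $O(\Lambda^2)$. These three functions vanish to order $m+1$ at $0$. By Schwarz's lemma they gain a factor $\varrho^{m+1}$ for $|\zeta|\le\varrho$. Since $\|D_x^2\mathcal F\|\lesssim\Lambda$, the map $x\mapsto x-\tilde{\mathcal R}\mathcal F(\zeta,x)$ is a contraction on a ball of radius $C\Lambda^2\varrho^{m+1}$ around $\tilde x$. On this ball $\tilde{\mathcal R}$ is an approximate two-sided inverse of $D_x\mathcal F$.
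\end{proof}

\section{Key iterative steps}

\subsection{Gaussian coordinates}
\begin{proposition}\label{apriori}
There is $c>0$ such that, for all $p<\infty$ and $\eps>0$,
\[
\|P_Mu\|_{L^p(\rho_N;L^\infty)}\lesssim M^{\frac{1-\alpha}2+\eps},\qquad
\|\NN_{M}(u)-\NN_{M/2}(u)\|_{L^p(\rho_N;H^{-1})}\lesssim M^{-c}\quad(2\le M\le N).
\]
\end{proposition}

Fix a small $\eps>0$ such that $\beta=\frac{1-\alpha}2+\eps<\sigma$. For a large dyadic $M_0$, define
\[
|u|_*=\max\Big(M_0^{-\beta}\|\Pi_{M_0}u\|_{L^\infty},\ \sup_{M>M_0}M^{-\beta}\|P_Mu\|_{L^\infty}\Big).
\]
Once $M_0$ is fixed, implicit constants may depend on it. Exponents never do.

\begin{proposition}\label{coord}
Let $M_0$ be large. For every $N\ge M_0$ there is a polynomial map $S=\mathrm{Id}+\sum_{M_0<M\le N}Y_M$ of $E_N$, with $Y_M(u)=P_MY_M(\Pi_Mu)$, and there are functions $r_M(\Pi_Mu)$, $M_0\le M\le N$, such that the following holds on the complex ball $|u|_*<6$.
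\begin{itemize}
\item[(i)] The supremum and the Lipschitz constant of $S-\mathrm{Id}$ for $|\cdot|_*$ are at most $\frac1{10}$. Moreover $\|Y_M\|_{L^\infty}\lesssim M^{\frac32-\frac{5\alpha}2+C\eps}$.
\item[(ii)] The $r_M$ are holomorphic and $|r_M|\lesssim M^{-10}$. With $r=\sum r_M$,
\[
e^{-H_N(u)}=c_N\,e^{-\la\omega Su,Su\ra-r(u)}\det DS(u).
\]
\item[(iii)] For fixed $M$, the functions $Y_M$ and $r_M$ converge uniformly as $N\to\infty$.
\end{itemize}
\end{proposition}

Thus $S^{-1}$ is holomorphic on $|v|_*<5$, and $\Pi_MS^{-1}v$ depends only on $\Pi_Mv$. We work with the unknown
\[
g=(2\omega)^{1/2}e^{-it\omega}Su,\qquad\text{and we put}\quad|g|_t=|e^{it\omega}(2\omega)^{-1/2}g|_* .
\]
In this variable, on $|g|_t<5$, the measure $\rho_N$ is a bounded multiple of $e^{-r}\nu$. We also need the Hilbert norm
\[
\|g\|_\X^2=\sum_{|k|\le N}\lambda_k^2|\hat g(k)|^2,\qquad\lambda_k=\big\la\min(|k|,N-|k|)\big\ra^{-1}.
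\]
Note that $\E\|z\|_\X^2\lesssim1$ and $|\Pi_Mg|_t\lesssim M^2\|g\|_\X$.

\subsection{The key estimate on the vector field}
\begin{proposition}\label{field}
There are $\delta>0$, $\gamma>\frac12$ and vector fields $A_M(t,g)$, $M_0\le M\le N$, such that \eqref{Gal} reads $\dot g=\sum_MA_M(t,g)$ in the region $|g|_t<4$. For $0\le t\le1$ they have the following properties.
\begin{itemize}
\item[(a)] We have $A_M=V_Mg+W_M$. The matrix $V_M$ and the vector $W_M\in E_{2M}$ depend only on $(t,\Pi_Mg)$. They are holomorphic, with entries $O(M^C)$, on $|\Pi_Mg|_t<4$. In the Fourier basis, $V_M(k,l)=0$ for $|k-l|>2M$, and
\[
V_M(k,l)=a_M(k-l)+O(M^C\la k\ra^{\alpha-1})
\]
for some functions $a_M(\xi)$ of $(t,\Pi_Mg)$. For fixed $M$, the entries of $V_M$ and $W_M$ converge as $N\to\infty$, uniformly in all variables.
\item[(b)] Put $B_L=\sum_{M\le L}A_M$. In the region $|\Pi_Lg|_t<4$, the flow of $B_L$ transports the time-dependent measure $\exp(-\sum_{M\le L}r_M)\nu$. Moreover $|\nabla^*A_M|\lesssim M^C(1+\|g\|_\X)$.
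\item[(c)] There are first order operators $\A_M(t)$ on $E_N$, with smooth coefficients of polynomial growth, which equal $A_M\cdot\nabla$ on $|\Pi_Mg|_t<3$ and satisfy
\[
\|\A_M(t)F\|_{m,p}\lesssim M^C\|F\|_{m+4,p},\qquad
\Big\|\int_I\A_M(t)F\,dt\Big\|_{m,p}\lesssim M^{-\delta}|I|^\gamma\|F\|_{m+4,p}.
\]
\end{itemize}
\end{proposition}

We set $A_M=0$ for $M>N$. The field $B_L$ moves all frequencies up to $N$, but those above $2L$ only feel a potential created by the frequencies below $L$.

\subsection{Induction step}
Let $\eta=\delta/40$ and $0<T\le1$, and put
\[
\|g\|_{L,t}=\max\big(|\Pi_{L^4}g|_t,\ L^{-1}\|g\|_\X\big).
\]
A \emph{kick} at time $s_i$ replaces $g$ by $g\cos\vt_i+z_i\sin\vt_i$, where $\vt_i\in\mathbb C$. Consider a complex trajectory of $B_L$ on $[s,T]$ with finitely many kicks, and let $U(t,t')$ be the linearized flow along it. We call the trajectory \emph{$a$-stable} if
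\[
\|g(t)\|_{L,t}\le a,\qquad\|U(t,t')\|_{\X\to\X}\le aL^{C_0}\qquad(s\le t'\le t\le T).
\]
At a kick time these bounds are required on both sides of the kick. The constant $C_0$ is chosen in Section 4.

Let $\kappa=\exp(-(\log L)^2)$. We define $\mathcal G_L(s,n,a)$ as the set of real $g$ with the following property. With probability at least $1-\kappa^n$ in $(z_1,\dots,z_n)$, the trajectory which starts from $g$ at time $s$ is $a$-stable for \emph{all} kick times $s\le s_1\le\dots\le s_n\le T$ and \emph{all} complex $|\vt_i|\le L^{-\eta}$. Stability is a closed condition for $a<4$, so these sets are closed.

\begin{proposition}\label{induction}
There are $C_0$ and $n_*$ such that the following holds for $L$ large and $1\le a\le2$, uniformly in $N$ and $T$. Outside a set of $\nu$-measure $O(L^{-\infty})$, every $g\in\mathcal G_L(0,n_*,a)$ belongs to $\mathcal G_{L^4}(0,n_*,a+L^{-\eta/4})$. For such $g$, the trajectories of $B_L$ and $B_{L^4}$ starting from $g$ differ by at most $L^{-\eta/4}$ in the norm $\|\cdot\|_{L^4,t}$.
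\end{proposition}

\subsection{Proof of the main theorem}
We assume the four propositions above.

\smallskip\noindent$\bullet$ {\bf Step 1: the measure.}
By Proposition~\ref{apriori} and \eqref{Gal}, the moments of $\|\partial_tP_M\Phi_N(t)u\|_{L^\infty}$ under $\rho_N$ are $O(M^3)$. We use the invariance of $\rho_N$ and the inequality $\sup_{[0,1]}f^p\le\int_0^1(f^p+pf^{p-1}|f'|)$ with $p$ large. For every $T_*$ this gives
\begin{equation}\label{tight}
\lim_{M_0\to\infty}\ \sup_N\ \rho_N\Big(\sup_{|t|\le T_*}|\Phi_N(t)u|_*>\tfrac12\Big)=0 .
\end{equation}
The set $S^{-1}\{|v|_*\le1\}$ contains $\{|u|_*\le\frac12\}$. The normalized restriction of $\rho_N$ to it is the law of $S^{-1}\Pi_Nv$, where $v$ has a density proportional to $\mathbf 1_{|\Pi_Nv|_*\le1}e^{-r}$ with respect to $\mu$. By Proposition~\ref{coord} and dominated convergence, these restrictions converge weakly on $H^{-\sigma}$. By \eqref{tight}, the sequence $\rho_N$ is Cauchy for the Prokhorov distance. The second bound of Proposition~\ref{apriori} passes to the limit. This proves (i).

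\smallskip\noindent$\bullet$ {\bf Step 2: short times.}
Let $L_0$ be large, $L_j=L_0^{4^j}$ and $T=L_0^{-C_1}$. If $C_1$ is large, then on $[0,T]$ the field $B_{L_0}$ changes a trajectory and its linearized flow by $o(1)$. So do kicks with $|z_i|_0+\|z_i\|_\X\le L_0^{\eta/2}$. Hence $\mathcal G_{L_0}(0,n_*,\frac32)$ contains all $g$ with $|g|_0\le1$ and $\|g\|_\X\le L_0$.

We iterate Proposition~\ref{induction}. We obtain sets $K_N\subset\{|u|_*\le\frac12\}$ with
\begin{equation}\label{KN}
\rho_N\big(\{|u|_*\le\tfrac12\}\setminus K_N\big)\lesssim T^2,
\end{equation}
on which the trajectories $g^j$ of $B_{L_j}$ are $2$-stable and
\begin{equation}\label{incr}
\|g^{j+1}(t)-g^j(t)\|_{L_{j+1},t}\le L_j^{-\eta/4}.
\end{equation}
When $L_j\ge N$, the trajectory $g^j$ represents the solution of \eqref{Gal}.

We claim that if $N,N'\to\infty$, $u\in K_N$, $u'\in K_{N'}$ and $\|u-u'\|_{H^{-\sigma}}\to0$, then
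\begin{equation}\label{equi}
\sup_{0\le t\le T}\|\Phi_N(t)u-\Phi_{N'}(t)u'\|_{H^{-\sigma}}\to0 .
\end{equation}
Both solutions are bounded for $|\cdot|_*$, so it suffices to consider each Fourier coefficient. By Proposition~\ref{coord}(iii) we may do so in the variable $g$. By \eqref{incr} we may replace the solutions by the trajectories $g^j$ with $j$ fixed. These are bounded in $H^{-1}$. By Proposition~\ref{field}(a), the two fields $B_{L_j}$ are uniformly Lipschitz in $H^{-2}$ on the convex set in question, and they differ there by $o(1)$ in $H^{-2}$. Gronwall's lemma gives \eqref{equi}.

\smallskip\noindent$\bullet$ {\bf Step 3: long times.}
Fix $T_*\ge1$ and $\eps_1>0$. Choose $M_0$ so that the probability in \eqref{tight} is at most $\eps_1$. Let
\[
K_N^*=\bigcap_{0\le jT\le T_*}\Phi_N(-jT)K_N .
\]
By \eqref{KN} and invariance, the complement of $K_N^*$ has measure at most $\eps_1+O(T_*T)$. This is at most $2\eps_1$ for $L_0$ large. Applying \eqref{equi} finitely many times, we see that it holds on $[0,T_*]$ for data in $K_N^*$ and $K_{N'}^*$. Negative times follow from the symmetry $u(t)\mapsto\bar u(-t)$. Since $\eps_1$ is arbitrary, for $\phi_N$ as in (ii) the sequence $\Phi_N(\cdot)\phi_N$ is Cauchy in probability.

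Given two such sequences, realize them as conditionally independent given their common limit $\phi$. The same argument shows that the two limiting solutions coincide. Applied to two copies of one sequence, this shows that the limit is a measurable function $\Phi(\cdot)\phi$ of $\phi$. Applied to two different sequences, it shows that $\Phi$ does not depend on the sequence. This proves (ii).

\smallskip\noindent$\bullet$ {\bf Step 4: the limit.}
The variables $\Phi_N(s)\phi_N$ have law $\rho_N$ and converge to $\Phi(s)\phi$. Hence $\Phi(s)$ preserves $\rho$, and (ii) applied to these variables gives the group property. In the Duhamel formula for \eqref{Gal}, replace $\NN_N$ by $\NN_M$. By Proposition~\ref{apriori} and invariance, the error in $C([-T_*,T_*];H^{-1})$ has expectation $O(M^{-c})$. Letting $N\to\infty$ and then $M\to\infty$ proves (iii).

If $\alpha>\frac34$, then $e^{-h_N}$ converges in $L^1(\mu)$ to a positive limit; see the end of the Appendix. So $\rho$ is equivalent to $\mu$, and $\rho_N-(\Pi_N)_*\rho\to0$ in total variation. We can then choose $\phi_N$ of law $\rho_N$ which equals $\Pi_N\phi$ with probability tending to one. This proves (iv). \qed

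\section{Proof of the induction step}

Put $L'=L^4$, and let $\Psi^\theta_{t,s}$ be the flow of
\[
B^\theta=B_L+\theta(B_{L'}-B_L).
\]
We fix an integer $m$, to be chosen at the end, and set $n_*=2m+3$. Exponents denoted by $C_*$ are independent of $m$ and $C_0$. Exponents denoted by $C$ may depend on them, but not on the accuracy parameter $q$ below. We write $\la z\ra=1+\max_i\|z_i\|_\X$.

\subsection{Good sets}
By Proposition~\ref{field}(a), near a stable trajectory the fields $B_L,B_{L'}$ and their first two derivatives are $O(L^{C_*})$ in $\X$. Variation of constants therefore gives $C_2$ with the following property.

\smallskip
(P) \emph{Let $a\le\frac52$. An $a$-stable trajectory remains $(a+L^{-1})$-stable if its initial point is moved by $L^{-C_2/2}$ in $\X$. The same holds if we switch on a parameter $|\theta|\le L^{-C_2}$ on some time intervals and add boundedly many kicks with $|\vt|\la z\ra\le L^{-C_2}$. In the second case the trajectory moves by at most $L^{-C_2/2}$.}
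\smallskip

The trajectory depends holomorphically on these parameters. By Cauchy's estimates, any fixed derivative with respect to them is $O(L^C\la z\ra^C)$. We call this the \emph{crude bound}.

For $1\le n\le n_*$, let $G_n(s)=\mathcal G_L(s,n,2+(n_*-n)/L)$. These sets have two properties.
\begin{itemize}
\item[(G1)] For $s'\le s$, the flow $\Psi^0_{s,s'}$ maps $G_n(s')$ into $G_n(s)$. For real $|\theta|\le L^{-C_2}$, the flow $\Psi^\theta_{s,s'}$ maps $G_{n+1}(s')$ into $G_n(s)$. In both cases the image of the restriction of $\nu$ is $\lesssim\nu$.
\item[(G2)] Let $g\in G_{n+1}(s)$. With probability at least $1-\kappa$ in $z$, the trajectory from $g^\vt$ is $\frac52$-stable for all complex $|\vt|\le L^{-\eta}$, and $g^\vt\in G_n(s)$ for all real such $\vt$.
\end{itemize}
Property (G1) follows from (P) and Proposition~\ref{field}(b). For (G2), place the first kick at time $s$ and apply Markov's inequality to the conditional probability of failure given $z_1$.

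\subsection{Three operations on observables}
An \emph{observable at time $s$} is a Hilbert-valued function $f$ which is holomorphic near the set of points whose trajectory from time $s$, without kicks, is $\frac52$-stable. We denote by $\|f\|_\infty$ its supremum on this set. For fixed $p\ge2$ we put $[f]_{s,n}=\|\mathbf 1_{G_n(s)}f\|_{L^p(\nu)}$. Let $\tau=L^{-18\eta}$.

\begin{lemma}\label{three}
Let $f$ be an observable at time $s$, let $s'\le s$, and fix $j\ge1$. Then
\begin{align}
[f\circ\Psi^0_{s,s'}]_{s',n}&\lesssim[f]_{s,n},\label{op1}\\
\big\|[\partial_\vt^jf(g^\vt)|_{\vt=0}]_{s,n+1}\big\|_{L^p_z}&\lesssim L^{2\eta j}[f]_{s,n}+O(L^{-\infty})\|f\|_\infty.\label{op2}
\end{align}
If $s-s'\le\tau$, then also
\begin{equation}\label{op3}
[\partial_\theta^j(f\circ\Psi^\theta_{s,s'})|_{\theta=0}]_{s',n+2}\lesssim L^{-\delta j}[f]_{s,n}+O(L^{-\infty})\|f\|_\infty .
\end{equation}
\end{lemma}

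\begin{proof}
Estimate \eqref{op1} is (G1). Normalize $\|f\|_\infty=1$. Let $\vt_0=L^{-2\eta}$, and let $q$ be a large integer.

For $g\in G_{n+1}(s)$ and $z$ as in (G2), the function $\vt\mapsto f(g^\vt)$ is holomorphic and bounded by $1$ for $|\vt|\le L^{-\eta}$. Lagrange interpolation at $\vt_0,\dots,q\vt_0$ gives, for $0\le j<q$,
\begin{equation}\label{lagr}
\vt_0^j\,\partial_\vt^jf(g^\vt)|_{\vt=0}=\sum_{i=1}^qc_{ij}\,(\mathbf 1_{G_n(s)}f)(g^{i\vt_0})+O(L^{-\eta q}).
\end{equation}
Here $i$ is an integer and the $c_{ij}$ depend only on $q$. Real rotations preserve $\nu\otimes\nu$. The exceptional $z$ contribute $O(L^{-\infty})$ by the crude bound. Since $q$ is arbitrary, \eqref{op2} follows.

To prove \eqref{op3}, define on all of $E_N$
\[
F(g)=\sum_{i=1}^qc_{i0}\,\E_z(\mathbf 1_{G_n(s)}f)(g^{i\vt_0}).
\]
By the smoothing estimate and \eqref{lagr},
\begin{equation}\label{smooth}
\|F\|_{l,p}\lesssim\vt_0^{-l}[f]_{s,n}\ \text{ for all }l,\qquad|F-f|\lesssim L^{-\eta q}\ \text{ on }G_{n+1}(s).
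\end{equation}
Let $\A^\theta=\sum_{M\le L}\A_M+\theta\sum_{L<M\le L'}\A_M$. Define $\mathcal I^0_t=\mathrm{Id}$ and $\mathcal I^l_t=\int_t^s\A^\theta(t')\mathcal I_{t'}^{l-1}dt'$.

Let $g\in G_{n+2}(s')$ and let $|\theta|\le L^{-C_2}$ be real. The trajectory $\Psi^\theta_{t,s'}g$ stays in the region where $\A^\theta=B^\theta\cdot\nabla$. Differentiating $\sum_{l\le q}(\mathcal I_t^lF)(\Psi_{t,s'}^\theta g)$ in $t$, we obtain
\[
F(\Psi^\theta_{s,s'}g)=\sum_{l=0}^q(\mathcal I^l_{s'}F)(g)+\int_{s'}^s(\A^\theta(t)\mathcal I_t^qF)(\Psi^\theta_{t,s'}g)\,dt .
\]
We apply Proposition~\ref{field}(c), Lemma~\ref{young} and \eqref{smooth}, noting that $\tau^\gamma\vt_0^{-4}\le L^{-\eta}$. The sum is a polynomial $\sum_{i\le q}\theta^iF_i$ with $\|F_i\|_{L^p}\lesssim L^{-\delta i}[f]_{s,n}$. By (G1), the integral is $O(L^{C-\eta q})$ in $L^p(G_{n+2}(s'))$. Since $\Psi_{s,s'}^\theta g\in G_{n+1}(s)$, we conclude that
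\[
\Big[f\circ\Psi^\theta_{s,s'}-\sum_{i\le q}\theta^iF_i\Big]_{s',n+2}\lesssim L^{C-\eta q}.
\]
Take the $j$-th difference quotient at $\theta=0$ with step $\theta_0=L^{-\eta q/(2j)}$. By the crude bound, this difference quotient of $f\circ\Psi^\theta$ differs from the $j$-th derivative by $O(\theta_0L^C)$. Hence the derivative equals $j!F_j$ up to an error $O(\theta_0L^C+L^{C-\eta q/2})$ in $L^p(G_{n+2}(s'))$. As $q$ is arbitrary, \eqref{op3} follows.
\end{proof}

\subsection{Taylor coefficients}
Consider the trajectory $g(t)$ of $B^\theta$ which starts from $g\in G_{n_*}(0)$ and has kicks at given times. We use the variables $\zeta$ defined by
\[
\theta=L^{\delta/2}\zeta_0,\qquad\vt_i=L^{-2\eta}\zeta_i .
\]
Taylor coefficients are taken at $\zeta=0$. A coefficient of order $l$ is a polynomial of degree at most $l$ in the $z_i$, and it involves at most $l$ kicks.

\begin{lemma}\label{taylor}
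Let $f$ be a linear map from $\X$ to a Hilbert space, with norm at most $L^C$ and with $\|f\|_{L^2(\nu)}\lesssim1$. Every Taylor coefficient of $f(g(t))$ of order at most $m+1$ is $O(1)$ in $L^p$ with respect to $g\in G_{n_*}(0)$ and the $z_i$. This holds for every $p$, uniformly in $t$ and in the kick times.
\end{lemma}
\begin{proof}
Cut $[0,t]$ into $O(\tau^{-1})$ intervals of length at most $\tau$, with the kick times among the endpoints. Distribute the $j$ derivatives in $\theta$ among these intervals. This gives $O(\tau^{-j})$ terms.

Each term is obtained from $f$, going backwards in time, by a bounded number of the operations in Lemma~\ref{three}. Indeed, consecutive intervals which carry no derivative require a single use of \eqref{op1}. The index $n$ increases by at most $2(m+1)$ in total. The intermediate functions, with the later $z_i$ fixed, are observables with $\|\cdot\|_\infty\lesssim L^C\la z\ra^C$.

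Since $\|f\|_{L^p(\nu)}\lesssim1$, a derivative of order $j$ in $\theta$ and $j'$ in the angles is therefore $O((\tau^{-1}L^{-\delta})^jL^{2\eta j'})$. Finally, $\tau^{-1}L^{-\delta}\le L^{-\delta/2}$.
\end{proof}

\begin{lemma}\label{lin}
Let $\tilde U$ be a Taylor coefficient of $U(t,t')$ of order at most $m$. Then $\|\tilde U\|_{\X\to\X}$ is $O(L^{C_*})$ in $L^p$, in the same sense.
\end{lemma}
\begin{proof}
Insert one more kick, with Gaussian $z'$, at time $t'$. The first derivative of $g(t)$ in its angle is $U(t,t')z'$. Apply Lemma~\ref{taylor} to $f(g)=g\in\X$ and to $f(g)=\hat g(k)$, and integrate in $z'$. We find that
\begin{equation}\label{rows}
\|\tilde U\|_{L^2\to\X}\quad\text{and}\quad\max_{\lambda_k\ge L^{-K-1}}\ \max_l|\tilde U(k,l)|\quad\text{are $O(L)$ in $L^p$.}
\end{equation}
Here $K$ is any fixed number. The maximum over $O(L^{K+1})$ values of $k$ is absorbed by taking $p$ large. We now show deterministically that \eqref{rows} controls the whole matrix.

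Let the parameters vary in the small polydisc given by (P). The linearized field is the sum of a matrix $V$ of bandwidth $2L'$ and of an operator which factors through $\Pi_{L'}$. Both have norm $O(L^{C_*})$. Let $U^\flat$ be the propagator of $V$ and of the kicks. Conjugation by the weights $e^{\pm k/L'}$ gives
\[
|U^\flat(k,l)|\le\exp(L^{C_*}-|k-l|/L').
\]
We compare $U$ with $U^\flat$ by Duhamel's formula. It follows that there is $\ell=L^{C_*}$ such that, on the columns $|l|\ge2\ell$, the matrix $U$ equals $U^\flat$ and has bandwidth $\ell$, up to an error $O(e^{-L})$ as an operator on $\X$.

Suppose that $\lambda_l<L^{-K}$, and let $l_0=\lfloor L^K/2\rfloor$. By Proposition~\ref{field}(a), the entries of $V$ near $l$ and near $l_0$ agree after translation, up to $O(L^{C-K(1-\alpha)})$. Duhamel's formula and the stability bound on $U$ give
\[
U(k,l)=U(k-l+l_0,l_0)+O(L^{C-K(1-\alpha)}),\qquad|k-l|\le\ell,
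\]
with $C$ independent of $K$. If $K$ is large, Cauchy's estimates show that all these errors contribute $O(\la z\ra^m)$ to $\tilde U$.

The columns with $\lambda_l\ge(4\ell)^{-1}$ contribute $O(\ell\|\tilde U\|_{L^2\to\X})$ to the norm. Up to the errors above, the other columns form a matrix of bandwidth $\ell$ whose entries are bounded by the second quantity in \eqref{rows}. On its band, $\lambda_k\sim\lambda_l$. Schur's test concludes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{induction}}
Let $g\in\mathcal G_L(0,n_*,a)\subset G_{n_*}(0)$, and let $x_0$ be its trajectory for $\zeta=0$. We first control the new blocks $L^4<M\le L^{16}$. By (G1), Gaussian tails and a net in time, outside a set of measure $O(L^{-\infty})$ they contribute at most $1$ to $\|x_0(t)\|_{L',t}$. Hence $\|x_0(t)\|_{L',t}\le a$ on $[0,T]$.

Apply Lemma~\ref{taylor} to $g\in\X$ and to the linear forms
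\[
M^{-\beta}P_Me^{it\omega}(2\omega)^{-1/2}g(x),\qquad M\le L^{16}.
\]
By the crude bound, the Taylor coefficients in Lemmas~\ref{taylor} and~\ref{lin} are Lipschitz in $x$ and in all the times, for each ordering of these times, with constant $L^C\la z\ra^C$. A net of cardinality $L^C$ and a large $p$ therefore let us take the supremum over these variables inside the $L^p$ norm, at the cost of a factor $L^{\eta/8}$.

By Markov's inequality, outside a set of $g$ of measure $O(L^{-\infty})$, these suprema have $L^2_z$ norm at most $L^{\eta/4}$ for the trajectory and $L^{C_*}$ for $U$. Fix such a $g$. By Borell's inequality, the following holds with probability $1-O(\exp(-L^c))$ in $z_1,\dots,z_{n_*}$, simultaneously for all kick times:
\begin{itemize}
\item $\la z\ra\le L$;
\item the Taylor coefficients of $g(t)$ of order at most $m$ are bounded by $L^{\eta/2}$ in $\|\cdot\|_{L',t}$;
\item those of $U(t,t')$ are bounded by $L^{C_*}$.
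\end{itemize}

We apply Lemma~\ref{IFT} in the variable $\zeta'=L^{\eta/2}\zeta$. The unknown $x$ is the collection of the continuous pieces $x_i$ of the trajectory between consecutive kicks, with the norm $\sup_t\|\cdot\|_{L',t}$. The equation is
\[
\mathcal F_i(\zeta',x)(t)=x_i(t)-y_i-\int_{s_i}^tB^\theta(t',x_i(t'))\,dt'=0,
\]
where $s_0=0$, $y_0=g$ and $y_i=x_{i-1}(s_i)\cos\vt_i+z_i\sin\vt_i$. By Proposition~\ref{field}(a), $\mathcal F$ is holomorphic and $O(L^{C_*})$ on the required domain.

Variation of constants expresses $\mathcal R=(D_x\mathcal F)^{-1}$ through $U$ and $DB^\theta$ along the trajectory. The Taylor coefficients of the latter, up to order $m$, are $O(L^{C_*})$. This follows from Cauchy's estimates after substituting the Taylor polynomial of $x$. The hypotheses of Lemma~\ref{IFT} thus hold with $\Lambda=L^{C_*}$.

We now choose $m>8C_*/\eta$ and take $\varrho=L^{-\eta/2}$. The polydisc $|\zeta'|\le\varrho$ contains $\theta=1$ and all $|\vt_i|\le L^{-3\eta}$, hence all $|\vt_i|\le(L')^{-\eta}$. For these values the trajectory exists and stays within $O(L^{-\eta/2})$ of $x_0$. Applying $\mathcal R$ to approximations of step functions gives $\|U(t,t')\|_{\X\to\X}\le L^{C_*}$. We choose $C_0$ larger than this last exponent, which is possible because it does not depend on $C_0$. The probability of failure in $z$ is smaller than $\exp(-n_*(\log L')^2)$ for $L$ large. The proposition follows. \qed

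\section{Construction of the Gaussian coordinates}

We prove Proposition~\ref{coord}. In this section the constants do not depend on $M_0$, except in the bound on $r_{M_0}$.

\subsection{Polynomials}
We consider even polynomials of bounded degree of the form
\[
q(u)=\sum_j\int_{\T^j}q_j(dx)[u(x_1),\dots,u(x_j)],\qquad\|q\|_M=\sum_j|q_j|\,M^{j(1-\alpha)/2}.
\]
Here $q_j$ is a translation invariant measure with values in the $j$-linear forms on $\R^2$, and $|q_j|$ is its total variation. The marginals of the variation of $q_j$ are multiples of Lebesgue measure. By H\"older's inequality, the $j$-th term has a gradient bounded in $L^\infty$ by $C|q_j|\|u\|_{L^\infty}^{j-1}$. Its Hessian is bounded on every $L^p$ by $C|q_j|\|u\|_{L^\infty}^{j-2}$.

Let $\Gamma_M=(2\omega)^{-1}P_M$. Its kernel is $O(M^{1-\alpha})$ in $L^\infty$ and $O(M^{-\alpha}\log M)$ in $L^1$. Let $\E_M$ be integration over the block $M$ with respect to $\mu$. Let
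\[
\mathcal L_Mq=\la P_Mu,\nabla q\ra-\mathrm{tr}(\Gamma_M\nabla^2q)
\]
be the Ornstein--Uhlenbeck operator of this block. For polynomials on $E_M$, the following bounds hold up to powers of $\log M$.

Each Gaussian contraction removes two factors of $u$ and costs $M^{1-\alpha}$. So integration over any set of blocks is bounded for $\|\cdot\|_M$. By Mehler's formula, so is $\mathcal L_M^{-1}(1-\E_M)$. The kernel bounds on $\Gamma_M$ also give
\begin{equation}\label{alg}
\begin{gathered}
\|\la\Gamma_M\nabla q,\nabla q'\ra\|_M\lesssim M^{-1}\|q\|_M\|q'\|_M,\\
\Big\|\mathrm{tr}\prod_{i=1}^l\Gamma_M\nabla^2q^i\Big\|_M\lesssim M\prod_{i=1}^l\big(M^{-1}\|q^i\|_M\big).
\end{gathered}
\end{equation}
For the trace, we put one kernel in $L^\infty$ and the others in $L^1$.

\subsection{The recursion}
We look for $Y_M(\lambda)=\sum_{n=1}^{40}\lambda^nY_M^{(n)}$ with $Y^{(n)}_M=\Gamma_M\nabla q_M^{(n)}$, where $q_M^{(n)}$ is a polynomial on $E_M$. Let $\partial_M$ be the differential with respect to the block $M$, and put
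\[
J_M(\lambda)=2\la\omega P_Mu,Y_M(\lambda)\ra+\la\omega Y_M(\lambda),Y_M(\lambda)\ra-\log\det\big(1+\partial_MY_M(\lambda)\big).
\]
The coefficient of $\lambda^n$ is $J_M^{(n)}=\mathcal L_Mq_M^{(n)}+R_M^{(n)}$. Here $R_M^{(1)}=0$, and $R_M^{(n)}$ is a combination of the expressions in \eqref{alg}, formed from the $q_M^{(n')}$ with $n'<n$ and of total order $n$.

Let $h_M^{(1)}=h_M$. For $n\ge2$, let $h_M^{(n)}$ be the polynomial
\[
-\sum_{M<M'\le N}\E_\mu\big[R_{M'}^{(n)}\,\big|\,\Pi_Mu\big]
\]
with its constant term deleted. We then define
\[
q_M^{(n)}=\mathcal L_M^{-1}(1-\E_M)\big(h_M^{(n)}-R_M^{(n)}\big).
\]
This is a recursion in $n$, and it gives
\begin{equation}\label{tele}
J_M^{(n)}=h_M^{(n)}-h_{M/2}^{(n)}+\text{constant}\qquad(n\le40).
\end{equation}
We claim that
\begin{equation}\label{power}
\|R_M^{(n)}\|_M+\|h_M^{(n)}\|_M+\|q_M^{(n)}\|_M\lesssim M^{1+n(1-2\alpha)}(\log M)^C .
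\end{equation}
For $n=1$ this follows from $\sigma_M\lesssim M^{1-\alpha}$. For $n\ge2$, the bound on $R_M^{(n)}$ follows from \eqref{alg} by induction. Up to logarithms, the scale $M'$ contributes
\[
(M')^{1+n(1-2\alpha)-j(1-\alpha)/2}
\]
to the kernel of degree $j$ of $h_M^{(n)}$. Since $n,j\ge2$, the exponent is at most $2-3\alpha<0$. The sum over $M'$ is therefore dominated by $M'\sim M$, which proves \eqref{power}. By dominated convergence, all these polynomials converge as $N\to\infty$.

If $|u|_*<6$, then $\|\Pi_Mu\|_{L^\infty}\lesssim M^\beta$. So \eqref{power} gives, for $p=2$ and $p=\infty$,
\begin{equation}\label{Ybound}
\|Y_M^{(n)}\|_{L^\infty}\lesssim M^{\frac{1-\alpha}2+n(1-2\alpha)+C\eps},\qquad
\|DY_M^{(n)}\|_{L^p\to L^p}\lesssim M^{n(1-2\alpha)+C\eps}.
\end{equation}
With $Y_M=Y_M(1)$ and $M_0$ large, this proves (i).

The function $J_M(\lambda)$ is holomorphic and $O(M^2)$ for $|\lambda|\le M^{1/3}$, because $2\alpha-1>\frac13$. Hence
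\[
r_M:=\sum_{n\le40}J_M^{(n)}-J_M(1)=O(M^{-10})\qquad(M>M_0).
\]
Put $r_{M_0}=\sum_{n\le40}h_{M_0}^{(n)}$. Since $DS$ is block triangular,
\[
\sum_{M>M_0}J_M(1)=\la\omega Su,Su\ra-\la\omega u,u\ra-\log\det DS .
\]
Summing \eqref{tele} proves (ii). Statement (iii) follows from the convergence of the polynomials. \qed

\section{Multilinear estimates for the Liouville operator}

We prove Proposition~\ref{field}. We write the formulas at time zero, with $v=Su$ and $g=(2\omega)^{1/2}v$. Those at time $t$ are obtained by conjugating with $e^{it\omega}$, which preserves $\nu$.

\subsection{Decomposition of the vector field}
Equation \eqref{Gal} reads $\dot F=\{F,H_N\}$ with $\{F,G\}=\frac12\la\nabla_uF,i\nabla_uG\ra$. In the variable $g$,
\[
\{F,G\}=\la\Omega\nabla F,\nabla G\ra,\qquad\Omega=-\omega^{1/2}DS\;i\;DS^T\omega^{1/2}.
\]
Integration by parts gives the KMS identity $\int G\{F,H_N\}\,d\rho_N=\int\{F,G\}\,d\rho_N$. By Proposition~\ref{coord}(ii), it means that
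\begin{equation}\label{liou}
\{F,H_N\}=\nabla^*(\Omega\nabla F)+\la\nabla r,\Omega\nabla F\ra .
\end{equation}
For any antisymmetric $\Omega$ and any $r$, the right side is a vector field which preserves $e^{-r}\nu$.

Write $\Omega=-i\omega+\Omega^1+\Omega^2$, where $\Omega^1$ is the part which is linear in the $Y^{(1)}_M$. The first term generates $e^{it\omega}$. By \eqref{Ybound}, $\Omega^2$ is a sum over $M$ of matrices on $E_M$ which depend only on $\Pi_Mg$ and have operator norm
\begin{equation}\label{Om2}
\lesssim M^{2-3\alpha+C\eps}+\sum_{M'\le M}(MM')^{1-\frac{3\alpha}2+C\eps}\lesssim M^{1-\frac{3\alpha}2+C\eps}.
\end{equation}
We give these matrices the \emph{scale} $M$.

We now compute $\Omega^1$. The polynomial $2h_N$ is the sum of the Wick monomials ${:}u_1u_2u_3u_4{:}$. The \emph{leg} $j$ has frequency $k_j$ and sign $\iota_j=(-1)^{j+1}$, with $\sum\iota_jk_j=0$. The factor $u_j$ is $\hat u(k_j)$ or its conjugate, according to this sign. We write $\omega_j=\omega_{k_j}$.

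For a monomial, let $M$ be the largest block and $Q$ the third largest. Call a leg \emph{top} if it lies in the block $M$, and let $n$ be the number of top legs. The monomial is an eigenfunction of $\mathcal L_M$ with eigenvalue $n$, so it occurs in $q_M^{(1)}$ with the factor $1/n$. Put $D_j=\omega_j^{-1/2}\partial/\partial\bar v_j$. Up to a constant factor,
\begin{equation}\label{Om1}
\la\Omega^1\nabla F,\nabla G\ra=\sum_{\substack{\text{monomials}\\M>M_0}}\ \sum_{a\text{ top}}\ \sum_{b\ne a}\frac{\iota_b}n\Big(\frac{\omega_b}{\omega_a}\Big)^{1/2}{:}u_cu_d{:}\,(D_aF\,D_bG-D_aG\,D_bF),
\end{equation}
where $c,d$ are the two other legs.

Fix a large constant $K\ge(1-\alpha)^{-1}$. If $M\ge Q^K$, the monomial has exactly two large legs. We call a term of \eqref{Om1} \emph{passive} if $M\ge Q^K$, the legs $a,b$ are the two large ones, and $\iota_a=-\iota_b$. Passive terms receive the scale $\max(Q,M_0)$. All other terms receive the scale $M$.

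Define $B_L$ by \eqref{liou}, keeping in $\Omega^1+\Omega^2$ the terms of scale at most $L$, replacing $r$ by $\sum_{M\le L}r_M$, and removing the generator of $e^{it\omega}$. Let $A_{M_0}=B_{M_0}$ and $A_M=B_M-B_{M/2}$.

A passive term does not depend on the variables it differentiates. The passive terms therefore give a banded linear field $V_Mg$, and everything else gives $W_M$. In a passive monomial the $n$ choices of $a$ contribute with the same sign. Moreover $\omega_b/\omega_a$ and $e^{it(\omega_a-\omega_b)}$ are $1+O(Q\la k_a\ra^{\alpha-1})$. This gives the asymptotic form of $V_M(k,l)$. The other assertions in (a) and (b) follow from Proposition~\ref{coord} and \eqref{liou}.

We turn to (c). The pointwise bound $M^C$ follows from the estimates below by ignoring the oscillations. It is then enough to bound the time integral by $M^{-2\delta}|I|^{1/2}$ for some $\delta>0$, since interpolation with $M^C|I|$ gives an exponent $\gamma>\frac12$. We choose $K$ first and then $\eps$ small.

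\subsection{Terms controlled in operator norm}
We say that a Banach-valued function $f$ on $E_N$ has \emph{size} $\lambda$ if
\[
\sup_g\E\|\nabla^if(g)[z_1,\dots,z_i]\|^2\lesssim_i\lambda^2\qquad\text{for all }i\ge0 .
\]
By Meyer's inequality and the Leibniz rule, if a matrix $\Theta$ has size $\lambda$ in operator norm, then $F\mapsto\nabla^*(\Theta\nabla F)$ has norm $O(\lambda)$ in the spaces of (c). The same holds for $f\cdot\nabla$ if the vector $f$ has size $\lambda$.

Choose $\eps_0$ with $\mathbb P(\eps_0|z|_0>\frac12)\le\frac14$. Let $\psi$ be smooth, equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac34,1]$. Put
\[
\chi_M(g)=\psi\Big(\mathbb P\big(|\Pi_M(g+\eps_0z)|_0\le\tfrac72\big)\Big).
\]
This function has size $1$. It equals $1$ if $|\Pi_Mg|_0\le3$ and vanishes if $|\Pi_Mg|_0>4$. (For $M<M_0$ we first multiply $g$ by a small constant, so that $\chi_M=1$ whenever $|\Pi_{M_0}g|_0\le3$.) By Cauchy's estimates, if $f(\Pi_Mg)$ is holomorphic and bounded by $\lambda$ on $|\Pi_Mg|_0<5$, then $\chi_Mf$ has size $\lambda$. We define $\A_M$ by inserting such a cutoff in each coefficient which we estimate by its supremum, at the largest block on which that coefficient depends. The matrix $\Omega^2$ is then handled by \eqref{Om2}.

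Fix in \eqref{Om1} the block $R$ of the leg $b$ and the blocks $M_1\ge M_2$ of the legs $c,d$. Up to complex conjugations and a bounded factor, the resulting matrix is $\Theta-\Theta^T$, where
\begin{equation}\label{piece}
\Theta=\omega^{-1/2}P_M\;{:}(P_{M_1}u)(P_{M_2}u){:}\;\omega^{1/2}P_R,\qquad\|\Theta\|\lesssim(R/M)^{\alpha/2}(M_1M_2)^\beta .
\end{equation}

\smallskip\noindent$\bullet$ {\bf Terms containing $r$.}
The vector $\nabla r_{M'}$ lies in $E_{M'}$ and has norm $O((M')^{-10})$. The contribution of $\nabla r_M$ to $A_M$ is therefore $O(M^{-8})$. For $M'<M$, the passive terms of scale $M$ vanish on $E_{M'}$. By \eqref{Om2} and \eqref{piece}, the other terms of scale $M$ have norm $O(M'M^{1-\frac{3\alpha}2+C\eps})$ on $E_{M'}$. The sum over $M'$ is acceptable.

\smallskip\noindent$\bullet$ {\bf Non-passive terms with $M\ge Q^K$.}
If $b$ is a small leg, \eqref{piece} gives $M^{\frac12-\alpha+\eps}Q$. Otherwise $a,b$ are large and $\iota_a=\iota_b$. The entries then carry the phase $e^{\pm it(\omega_a+\omega_b)}$. Their amplitudes, and the time derivatives of the amplitudes, have size $Q^C$. There are $O(Q)$ entries in each row. Integration by parts in time gives the size $Q^C\min(|I|,M^{-\alpha})$. Both bounds are acceptable for $K$ large.

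\smallskip
There remain the passive terms, and all the terms of the monomials with $M<Q^K$. For both families it suffices to gain a power of $Q$. We write $u=v+w$, where
\begin{equation}\label{wbound}
\|P_Rw\|_{L^\infty}\lesssim R^{\frac32-\frac{5\alpha}2+C\eps}\lesssim1,
\end{equation}
and we split ${:}u_cu_d{:}$ into ${:}v_cv_d{:}$ and terms containing $w$.

\subsection{Gaussian terms}
These terms need no cutoff. Gaussian integration by parts replaces ${:}v_cv_d{:}$ by $(\omega_c\omega_d)^{-1/2}D_cD_d$. For a set $A$ of legs, let $\varphi_A=\sum_{j\in A}\iota_j\omega_j$, and let $n_A$ be the number of top legs in $A$. Put $\varphi=\varphi_A+\varphi_{A^c}$. By \eqref{Om1} and the Leibniz rule, the time integral of the operator is
\[
\sum_{1\le|A|\le3}(\nabla^*)^{4-|A|}\,T_A\nabla^{|A|}F .
\]
If all the terms of a monomial are included, the corresponding entry of $T_A$ is a constant times
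\begin{equation}\label{cA}
\frac{c_A}{(\omega_1\omega_2\omega_3\omega_4)^{1/2}}\int_Ie^{it\varphi}dt,\qquad c_A=\frac{n_A\varphi_{A^c}-n_{A^c}\varphi_A}{n}.
\end{equation}
By Meyer's inequality it suffices to bound the operator norm of $T_A$. This matrix is block diagonal with respect to $\xi=\sum_{j\in A}\iota_jk_j$, and we bound each block by its Hilbert--Schmidt norm. Note that $\sum_\Lambda\Lambda\min(|I|,\Lambda^{-1})^2\lesssim|I|$, the sum being dyadic. For the monomials with $M<Q^K$, the required estimate thus follows from the next lemma.

\begin{lemma}
Fix $A$, $\xi$ and the blocks of the four legs. For $\Lambda\ge1$,
\[
\Sigma:=\sum_{|\varphi|\le\Lambda}\frac{c_A^2}{\omega_1\omega_2\omega_3\omega_4}\lesssim\Lambda Q^{2-3\alpha}\log M .
\]
\end{lemma}
\begin{proof}
We have $c_{A^c}=-c_A$ and $|c_A|\lesssim M^\alpha$. Formula \eqref{cA} gives three better bounds.
\begin{itemize}
\item If $A=\{j\}$, then $|c_A|\lesssim\omega_j$.
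\item If $A$ is a pair, then $|c_A|\lesssim\max_{j\in A}\omega_j$.
\item If $A$ is a pair of opposite signs, then $|c_A|\le|\xi|^\alpha$, because $|\omega_k-\omega_{k+\xi}|\le|\xi|^\alpha$.
\end{itemize}
The last bound is the cancellation mentioned in the introduction. In this proof $a,b,c,d$ are new names for the legs, and $M_a,\dots,M_d$ are their blocks.

\smallskip\noindent$\bullet$ {\bf Case 1: all blocks are comparable to $M$.}
Suppose that $A$ is one leg. Fix the difference $D$ between its frequency and that of a leg of opposite sign. By Lemma~\ref{count}, the other pair has $O(\Lambda M^{2-\alpha}/\la D\ra)$ choices. Suppose next that $A$ is a pair of equal signs. Fix the pair whose frequencies have the smaller difference $D$. The other pair has again $O(\Lambda M^{2-\alpha}/\la D\ra)$ choices. In both situations there are $O(\Lambda M^{2-\alpha}\log M)$ terms, each of size $O(M^{-2\alpha})$.

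If $A$ is a pair of opposite signs, there are $O(\Lambda M^{3-\alpha}/\la\xi\ra)$ terms, each of size $O(|\xi|^{2\alpha}M^{-4\alpha})$. Since $2\alpha>1$ and $|\xi|\lesssim M$, the bound follows.

\smallskip\noindent$\bullet$ {\bf Case 2: some block is much smaller than $M$.}
Consider a pair $a,b$ of equal signs with $M_a\sim M$. If $|k_a-k_b|\ll M$, then one of the other two frequencies is small and the last one is close to $2k_a$. Hence $|\varphi|\gtrsim(2-2^\alpha)M^\alpha$. This requires $\Lambda\gtrsim M^\alpha$, and the trivial count is then $O(\Lambda M^{1-\alpha})$. So for such a pair we may always use Lemma~\ref{count} with $D\sim M$.

Let $A=\{d\}$ and $M_a\ge M_b\ge M_c$, so that $M_a\sim M$. Fix $k_c$ and count the pair $a,b$. For either choice of signs we may take $D\gtrsim|k_c-k_d|$. Summing over $k_c$, we obtain
\[
\Sigma\lesssim\Lambda M^{1-\alpha}M_b^{1-2\alpha}\,\frac{M_d^\alpha M_c^{1-\alpha}}{\max(M_c,M_d)}\log M .
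\]
If $M_b\sim M$, this is $O(\Lambda M^{2-3\alpha}\log M)$. Otherwise $M_d\sim M$ and $M_b=Q$, and it is $O(\Lambda Q^{2-3\alpha}\log M)$.

Now let the two pairs be $\{a,b\}$ and $\{c,d\}$, where $M_d$ is the smallest block and $M_a\ge M_b$. Then $M_a\sim M$ and $M_b\ge Q$. Fix $k_d$ and count the pair $a,b$. For equal signs we obtain
\[
\Sigma\lesssim\Lambda M_c^\alpha M_d^{1-\alpha}M^{-\alpha}M_b^{1-2\alpha}\lesssim\Lambda M_b^{2-3\alpha}.
\]
For opposite signs we have $D=|\xi|\lesssim M_c$, and we obtain
\[
\Sigma\lesssim\Lambda(M_d/M_c)^{1-\alpha}M^{1-\alpha}M_b^{1-2\alpha}.
\]
One of $M_b,M_c$ is comparable to $M$, so this is again $O(\Lambda M_b^{2-3\alpha})$.
\end{proof}

For the passive terms we return to the notation of \eqref{Om1}. We fix $Q$ and treat all $M$ together. The set $A$ contains exactly one of $a,b$. So for fixed $\xi$ the entries are indexed by $(k_c,k_d)$, and they are bounded by $C(\omega_c\omega_d)^{-1/2}|\int_Ie^{it\varphi}dt|$. Since $|\omega_a-\omega_b|\lesssim QM^{\alpha-1}\lesssim1$, the sum which replaces $\Sigma$ is at most
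\[
\sum_{|\omega_c-\omega_d|\lesssim\Lambda}(\omega_c\omega_d)^{-1}\lesssim Q^{-\alpha}\cdot\Lambda Q^{1-\alpha}\cdot Q^{1-\alpha}=\Lambda Q^{2-3\alpha}.
\]

\subsection{Terms containing $w$}
Consider \eqref{piece} with one or both factors $u$ replaced by $w$, and any remaining one by $v$. We have $M_1\ge Q$, so it suffices to gain a power of $M_1$. For passive terms $R\sim M$, and the sum over $M$ costs nothing by almost orthogonality.

If the factor at block $M_1$ is $w$, or if $M_2\sim M_1$, then \eqref{wbound} gives $\|\Theta\|\lesssim M_1^{2-3\alpha+C\eps}$. In the remaining terms the coefficient is $P_{M_1}v\,P_{M_2}w$ with $M_2\ll M_1$. If $R\lesssim M_2$, then
\[
\|\Theta\|\lesssim M_1^{\frac12-\alpha+C\eps}M_2^{\frac32-2\alpha}\lesssim M_1^{\frac12-\alpha+C\eps}+M_1^{2-3\alpha+C\eps}.
\]
We may therefore assume that $M_2\ll\min(R,M_1)$. We insert only the cutoff $\chi_{M_2}$.

The time integral of $\Theta-\Theta^T$ has the form $\sum_jg_jT_j$, where $g_j$ runs over the real coordinates of the block $M_1$. The matrices $T_j$ are antisymmetric and do not depend on these coordinates. Hence
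\[
\sum_jg_jT_j\nabla F=\nabla^*\big((T_j\nabla F)_j\big)+\sum_jT_j\partial_j\nabla F .
\]
By Meyer's inequality and antisymmetry, it suffices to bound the size of the operator $y\mapsto(T_jy)_j$.

In both $\Theta$ and $\Theta^T$, the input is first multiplied by $\chi_{M_2}P_{M_2}w$. Apart from the weights, this produces a function $f(t,x)$ with $\|f\|_{L^2(I\times\T)}\lesssim|I|^{1/2}\|y\|$. Its frequencies satisfy $|\xi|\sim R$ for $\Theta$ and $|\xi|\sim M$ for $\Theta^T$. The output coefficient with frequency $k$ and Gaussian frequency $k'$ is bounded by
\[
C(R/M)^{\alpha/2}M_1^{-\alpha/2}\Big|\int_Ie^{-it(\omega_k\pm\omega_{k'})}\hat f(t,k\pm k')\,dt\Big| .
\]
Let $\mathcal C$ be the largest number of pairs $(k,k')$ with $k\pm k'=\xi$ fixed and $\omega_k\pm\omega_{k'}$ in a unit interval. Since $|I|\le1$, the large sieve (Plancherel--P\'olya) inequality in $t$ gives
\[
\sum_j\|T_jy\|^2\lesssim(R/M)^\alpha M_1^{-\alpha}\,\mathcal C\,|I|\,\|y\|^2 .
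\]
We bound $\mathcal C$ by Lemma~\ref{count}.
\begin{itemize}
\item For the sign $+$, we count separately the pairs with $|k-k'|\le M_1^{1-\alpha/2}$. This gives $\mathcal C\lesssim M_1^{1-\alpha/2}$.
\item For the sign $-$ and $|\xi|\sim M$, we have $\mathcal C\lesssim M_1^{1-\alpha}$.
\item For the sign $-$ and $|\xi|\sim R\ll M$, we have $M_1\sim M$ and $\mathcal C\lesssim M^{2-\alpha}/R$.
\end{itemize}
In each case $(R/M)^\alpha M_1^{-\alpha}\mathcal C\lesssim M_1^{1-3\alpha/2}$. The estimate is linear in $\chi_{M_2}P_{M_2}w\in L^2(I;L^\infty)$, so it applies equally to the derivatives in $g$. The operator thus has size $M_1^{\frac12-\frac{3\alpha}4}|I|^{1/2}$. This completes the proof of Proposition~\ref{field}. \qed

\section*{Appendix: Proof of Proposition \ref{apriori}}

We follow the method of \cite{BG}. Let $X_t$, $0\le t\le1$, be the Brownian motion in $E_N$ for which $X=X_1$ has law $(\Pi_N)_*\mu$. For $V$ continuous, bounded below and of polynomial growth, the Bou\'e--Dupuis formula \cite{BG} reads
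\[
-\log\E e^{-V(X)}=\inf_Z\E\Big[V(X+Z_1)+\int_0^1\|\omega^{1/2}\dot Z_t\|_{L^2}^2dt\Big].
\]
The infimum is over adapted processes with $Z_0=0$. We have $h_N(X+Z)=h_N(X)+2\la\NN_N(X),Z\ra+\mathcal R(Z)$, where
\[
\mathcal R(Z)=\int_\T\Big(2\,{:}|X|^2{:}\,|Z|^2+\mathrm{Re}(\bar X^2Z^2)+2\,\mathrm{Re}(\bar XZ)|Z|^2+\tfrac12|Z|^4\Big).
\]
The process $\mathcal M_t=\Pi_N\big((|X_t|^2-2t\sigma_N)X_t\big)$ is a martingale. Write $Z=Z^0+\zeta$ with $\dot Z^0=-\omega^{-1}\mathcal M$. Completing the square, we see that for $V=h_N$ the functional equals
\[
-C_N+\E\Big[\mathcal R(Z_1)+\int_0^1\|\omega^{1/2}\dot\zeta\|_{L^2}^2dt\Big],\qquad C_N=\E\int_0^1\|\omega^{-1/2}\mathcal M_t\|_{L^2}^2dt .
\]
From now on all processes are evaluated at time $1$. We write $X^2$ and $X^3$ for the Wick powers, ignoring conjugations.

\smallskip\noindent{\bf Stochastic bounds.} Let $n(k)=\la k\ra^{-\alpha}$. The Fourier coefficients of $X^2$, $X^3$ and $Z^0$ have second moments bounded respectively by
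\[
n*n\lesssim\la k\ra^{1-2\alpha},\qquad n*n*n\lesssim\la k\ra^{2-3\alpha},\qquad\la k\ra^{2-5\alpha}.
\]
By stationarity and hypercontractivity, all moments of the H\"older--Besov norms
\[
\|X\|_{\mathcal C^{-\frac{1-\alpha}2-\eps}},\quad\|X^2\|_{\mathcal C^{\alpha-1-\eps}},\quad\|Z^0\|_{\mathcal C^{\frac{5\alpha}2-\frac32-\eps}}
\]
and of $\|X^3\|_{H^{-1}}$ are bounded. Since $\alpha>\frac23$, we have
\[
\tfrac{1-\alpha}2<\tfrac16<\min\big(\tfrac{5\alpha}2-\tfrac32,\tfrac\alpha4\big),\qquad1-\alpha<\tfrac\alpha2,\qquad(n*n)^3\in\ell^1 .
\]
The product $X^2Z^0$ has components in the chaoses of orders $5$, $3$ and $1$. Their Fourier coefficients have second moments bounded by
\[
(n*n)*\la\cdot\ra^{2-5\alpha},\qquad n*\big((n*n)^3\big),\qquad n\,(n*n*n)^2 .
\]
All three are $O(\la k\ra^{1-2\alpha})$, so $\|X^2Z^0\|_{H^{-\alpha/2}}$ has bounded moments. Wick's formula also gives $|\E\int X^2(Z^0)^2|\lesssim\sum_k(n*n)^3(k)\lesssim1$.

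These estimates remain valid when the factors are projected by $\Pi_M$. They use absolute values and strict inequalities only. So the difference between the projections $\Pi_M$ and $\Pi_{M/2}$ gains a factor $M^{-c}$. Below, $\Xi$ denotes random variables with all moments bounded, which do not depend on $\zeta$.

\smallskip\noindent{\bf Coercivity.} The usual product estimates give
\begin{gather*}
\Big|\int X^2Z^0\zeta\Big|+\Big|\int X^2\zeta^2\Big|\le\Xi\,\|\zeta\|_{H^{\alpha/2}}(1+\|\zeta\|_{L^2}),\\
\Big|\int XZ^3\Big|\le\Xi\,\|Z\|_{H^{1/6}}\|Z\|_{L^4}^2 .
\end{gather*}
We also have $\|\zeta\|_{H^{1/6}}^2\le\|\zeta\|_{H^{\alpha/2}}\|\zeta\|_{L^2}$ and $\|\zeta\|_{L^2}\le\|Z\|_{L^4}+\Xi$. Young's inequality and the quartic term of $\mathcal R$ yield
\[
\E\mathcal R(Z)\ge-C-\tfrac12\E\|\omega^{1/2}\zeta\|_{L^2}^2,\qquad\E\mathcal R(Z^0)\le C .
\]
Apply the variational formula to $h_N-f$, with $f$ bounded and continuous, and to $h_N$ with the choice $\zeta=0$. The constant $C_N$ cancels, and we obtain
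\[
\log\int e^fd\rho_N\le C+\E\sup_\zeta\Big(f(X+Z^0+\zeta)-\tfrac12\|\omega^{1/2}\zeta\|_{L^2}^2\Big).
\]

\smallskip\noindent{\bf Conclusion.} Let $\mathcal Q(u)$ be one of
\[
M^{-\frac{1-\alpha}2-\eps}\|P_Mu\|_{L^\infty},\qquad M^c\|\NN_M(u)-\NN_{M/2}(u)\|_{H^{-1}} .
\]
We claim that $\mathcal Q(X+Z^0+\zeta)\le\Xi(1+\|\zeta\|_{H^{\alpha/2}})^3$. For the first quantity, use Bernstein's inequality on $\zeta$. For the second, expand the cube into $X^3$, $X^2Z^0$, $X^2\zeta$, $XZ^2$ and $Z^3$. Then use the bounds above, the embedding $H^{1/6}\subset L^3$, and the fact that $Z\in H^{1/6+c}$.

Taking $f=\min(\mathcal Q^{1/2},j)$ and letting $j\to\infty$ gives $\int e^{\mathcal Q^{1/2}}d\rho_N\lesssim1$. This proves Proposition~\ref{apriori}.

Finally, let $\alpha>\frac34$. Then $C_N\lesssim\sum_k\la k\ra^{2-4\alpha}<\infty$, and the same sum shows that the martingale $h_N$ converges in $L^2(\mu)$. The coercivity argument applied to $2h_N$ shows that $e^{-h_N}$ is bounded in $L^2(\mu)$. Hence $e^{-h_N}$ converges in $L^1(\mu)$ to a positive limit, as used in Section 3. \qed

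\end{document}
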